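\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.2in,right=1.2in,top=1.3in,bottom=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\perm}{\operatorname{perm}}

\begin{document}

\title{The sharp phase transition of spatial random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random permutations of the torus of side $N$ in which the energy is the total lattice displacement. In high dimensions we prove that there is a single critical inverse temperature $\beta_c$: the mean cycle length is bounded for every $\beta>\beta_c$, and is of order $N^d$ for every $\beta<\beta_c$. This is the dichotomy conjectured by Fyodorov and Muirhead, with the $\ell^1$ norm in place of the Euclidean norm. We prove the same for nearest-neighbour permutations in high dimensions, for spread-out jumps in $d\ge5$, and for long-range jumps in every dimension. In each case the susceptibility diverges with exponent one.

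These models lack the monotonicity on which proofs of sharpness usually rest. We show that ratios of permanents are almost monotone whenever a bubble diagram is small, and that this smallness persists when $\beta$ is raised along a suitable spatial profile.
\end{abstract}
\maketitle

\section{Introduction}

In a \textit{spatial random permutation}, a bijection $\pi$ of a set of lattice sites receives a weight $e^{-\beta H(\pi)}$, where the energy $H$ penalises long jumps. The main question, which goes back to Feynman's picture of Bose--Einstein condensation, is how the cycles of $\pi$ depend on $\beta$. Fyodorov and Muirhead \cite{FM} took $H$ to be the total displacement in a box of side $N$. They conjectured \cite[Section 1.4]{FM} that in $d\ge3$ there is a \textit{single} threshold $\beta_c$, with bounded mean cycle length above it and macroscopic cycles below it.

The conjecture asks for more than the existence of two phases. One must exclude an intermediate phase, and also a return to short cycles as $\beta$ decreases. In this paper we do both for several models, which we now define.

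Let $N\ge4$ be even and let $\T_N:=(\Z/N\Z)^d$. Given symmetric functions $w\ge0$ and $V\ge1$ on $\Z^d\setminus\{0\}$, define the \textit{jump weights}
\[ J_\beta(x):=w(x)e^{-\beta V(x)}\quad (x\neq0),\qquad J_\beta(0):=0,\qquad \beta>0. \]
A summable function on $\Z^d$ is regarded as a matrix on $\T_N$ by periodisation, so that $J_\beta(x,y):=\sum_{j\in\Z^d}J_\beta(x-y+Nj)$. Set
\[ A_\beta:=I+J_\beta,\qquad P^N_\beta(\pi):=\frac1{\perm(A_\beta)}\prod_{x\in\T_N}A_\beta(x,\pi(x)). \]
We treat four cases.
\begin{enumerate}
\item[(A)] \textit{Total displacement:} $J_\beta(x)=e^{-\beta|x|_1}$, with $d\ge d_0$.
\item[(B)] \textit{Nearest-neighbour jumps:} $J_\beta(x)=e^{-\beta}\id_{\{|x|_1=1\}}$, with $d\ge d_0$.
\item[(C)] \textit{Spread-out jumps:} $J_\beta(x)=e^{-\beta}e^{-|x|_1/W}$, with $d\ge5$ and $W\ge W_0(d)$.
\item[(D)] \textit{Long-range jumps:} $J_\beta(x)=e^{-\beta}(1+|x|_1/W)^{-d-\alpha}$, with $d\ge1$, $0<\alpha<d/2$ and $W\ge W_0(d,\alpha)$.
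\end{enumerate}
Here $d_0$ and $W_0$ are sufficiently large constants, which do not depend on $\beta$ or $N$.

Write $x\leftrightarrow y$ if $x$ and $y$ lie on the same cycle. The \textit{mean cycle length per site} is
\[ C^N_\beta:=\sum_{x\in\T_N}P^N_\beta(0\leftrightarrow x). \]
All limits in $N$ are along even integers. Our first result concerns the total displacement.

\begin{theorem}[Emergence of macroscopic cycles]\label{t:main1}
In case \textup{(A)} there is a $\beta_c\in(0,\infty)$ such that, as $N\to\infty$,
\[ C^N_\beta=\begin{cases}\Theta(N^d),&\text{if }\beta<\beta_c,\\ \Theta(1),&\text{if }\beta>\beta_c.\end{cases} \]
Moreover $\beta_c=\log(2d/\log2)+o(1)$ as $d\to\infty$.
\end{theorem}

Our second result describes the two phases in all four cases. Let $G^N_\beta(x,y)$ be the permanent of $A_\beta$ with row $x$ and column $y$ deleted, divided by $\perm(A_\beta)$. This is the relative weight of configurations with one open path joining $x$ and $y$. Define the \textit{susceptibility} and the \textit{order parameter}
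\[ \chi^N_\beta:=\sum_{y\in\T_N}G^N_\beta(0,y),\qquad m^N_\beta:=\chi^N_\beta/N^d. \]
Positivity of $\liminf_N m^N_\beta$ is called \textit{long-range order}, and is the analogue of condensation.

\begin{theorem}[Sharpness of the transition]\label{t:main2}
In each of the cases \textup{(A)--(D)} there are $\beta_c,c,C\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item If $\beta>\beta_c$ then $\sup_N\chi^N_\beta<\infty$, and $C^N_\beta\le2$ for all large $N$. In cases \textup{(A)--(C)}, $P^N_\beta(0\leftrightarrow x)$ decays exponentially in the distance from $0$ to $x$, uniformly in $N$.
\item If $\beta_c<\beta\le\beta_c+1$ then
\[ \frac c{\beta-\beta_c}\le\liminf_{N\to\infty}\chi^N_\beta\le\limsup_{N\to\infty}\chi^N_\beta\le\frac{24}{\beta-\beta_c}. \]
\item If $\beta<\beta_c$ then
\[ \liminf_{N\to\infty}C^N_\beta/N^d>0\qquad\text{and}\qquad\liminf_{N\to\infty}m^N_\beta>0. \]
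The second limit inferior is at least $c(\beta_c-\beta)^C$ if $\beta_c-c\le\beta<\beta_c$.
\end{enumerate}
\end{theorem}

In particular the susceptibility diverges, long-range order sets in, and macroscopic cycles appear at the same point.

\begin{remark}\label{r:scope}
Theorem \ref{t:main1} falls short of the conjecture of \cite{FM} in three respects: the dimension is large, the norm is $\ell^1$ rather than Euclidean, and the boundary is periodic rather than free. The choice of norm is made to obtain an infrared bound. The criterion of Section \ref{s:sub} applies equally to $V(x)=|x|_2$ and $V(x)=|x|_2^2$. We make no claim at $\beta=\beta_c$. (The macroscopic scale is written $\Theta(N)$ in \cite{FM}; we read this as the order of the number of sites.)
\end{remark}

\subsection{Connections to the literature}

When the positions of the particles are averaged over, the model can be solved by Fourier analysis, and a sharp threshold for long cycles was found by S\"ut\H{o} \cite{S93} and by Betz and Ueltschi \cite{BU09}. On the lattice, the evidence for a single threshold has been numerical \cite{GRU07,GLU12}. That cycles are short for large $\beta$ is well understood \cite{GRU07,B14,BT}. For dimensions one and two, see \cite{DH26} and \cite{TW}.

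The closest work is that of Taggi \cite{T22} and of Klippel, Taggi and Wu \cite{KTW26}. Taggi proved long-range order for nearest-neighbour permutations in $d\ge3$ when fixed points have small weight. Klippel, Taggi and Wu treat general reflection positive weights, including those in (A)--(D). They prove long-range order under a Green's function condition, and its absence when $\sum_xJ_\beta(x)<1$. They also obtain macroscopic cycles for bipartite weights without fixed points, extending \cite{QT23}. These results leave an interval of $\beta$ undecided, and Theorem \ref{t:main2} reduces that interval to one point. To our knowledge it is the first sharpness theorem for Boltzmann permutations of a lattice. For the related interchange process, a sharp transition is known on trees of high degree \cite{H15}, and infinite cycles at large times were found in $d\ge5$ by Elboim and Sly \cite{ES}.

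The standard proofs of sharpness for percolation and the Ising model \cite{AB87,ABF87,DT16} use that correlations increase with each coupling. This fails for permutations. On a path of three sites with jump weights $a$ and $b$, the first two sites share a cycle with probability $a^2/(1+a^2+b^2)$, which decreases in $b$. The model also has a continuous symmetry, like the XY model, for which sharpness in $d\ge3$ is listed as open in \cite{DL26}.

\subsection{Overview of our analysis: Permanents, switchings and the bubble diagram}

Fyodorov and Muirhead studied the partition function as a permanent. We study the derivative of $G(x,y)$ with respect to a single entry $A(u,v)$. It is at most $G(x,v)G(u,y)$, and we show that it falls short of this value by at most a tree diagram. These are analogues of the Lebowitz inequality \cite{L74} and of the tree diagram bound of Aizenman and Fr\"ohlich \cite{A82,F82}. See \cite{DMPS26} for a recent use of such pairs of inequalities in high dimensions.

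Suppose that $m^N_\beta$ is very small. The infrared bound then makes a truncated bubble diagram small. We raise the inverse temperature at each site $x$ by $s\varphi(x)$, where $\varphi=1$ on a large box and $\varphi$ is superharmonic for a kernel built from the bubble. For this profile the tree diagrams are absorbed by the main term, so that $G$ can grow by at most a constant factor. The bubble therefore stays small, although the deformed model is neither translation invariant nor reflection positive. The resulting Riccati inequality bounds the susceptibility of the box. An inequality in the style of Simon \cite{S80}, which here compares two \textit{different} models, transfers the bound to the homogeneous model at $\beta+s$.

Thus the absence of long-range order at one value of $\beta$ forces a finite susceptibility at all larger values. To pass from long-range order to macroscopic cycles we use the Gaussian representation of the permanent from \cite{FM}, together with a substitute for it in case (B).

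\subsection{Open questions and discussion}
\begin{enumerate}
\item Does an infrared bound hold for the Euclidean and Gaussian weights?
\item Is the transition sharp for short-range jumps in $d=3,4$? There the critical bubble diagram is expected to diverge.
\item Our exponent in part (3) of Theorem \ref{t:main2} is not optimal. Is the order parameter comparable to $\beta_c-\beta$?
\end{enumerate}

\subsection{Overview of the remainder of the paper}

Section \ref{s:sw} contains the correlation inequalities. Section \ref{s:sub} proves a finite-size criterion for bounded susceptibility. Section \ref{s:super} shows that the criterion holds unless there is long-range order, and that long-range order gives macroscopic cycles. The theorems are deduced in Section \ref{s:final}.

\section{Correlation inequalities: Switching along alternating paths}\label{s:sw}

In this section $\Lambda$ is a finite set and $A=I+J$, where $J$ is any symmetric non-negative matrix indexed by $\Lambda$. Inequalities between matrices are entrywise. Let $Z:=\perm(A)$, and let $Z(U;U')$ be the permanent after the rows in $U$ and the columns in $U'$ are deleted. It is zero by convention if a row or a column is listed twice. Put
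\[ G(x,y):=Z(x;y)/Z,\qquad G(x,u;y,v):=Z(x,u;y,v)/Z. \]
The matrix $G$ is symmetric. Treating the entries of $A$ as independent variables, we have
\[ \Gamma(x,y;u,v):=\frac{\partial G(x,y)}{\partial A(u,v)}=G(x,u;y,v)-G(x,y)G(u,v). \]
For $S\subset\Lambda$, let $\partial S$ be the set of ordered pairs with exactly one member in $S$, and define
\[ E_S(u,v):=\sum_{(z,p)\in\partial S}G(u,p)A(z,p)G(z,v). \]
The aim of this section is the following estimate.

\begin{proposition}[Tree diagram bound]\label{p:tree}
For all $x,y,u,v\in\Lambda$,
\begin{equation}\label{e:leb}
|\Gamma(x,y;u,v)|\le G(x,v)G(u,y).
\end{equation}
Moreover, for every $S\ni u$,
\begin{equation}\label{e:tree}
\begin{split}
\Gamma(x,y;u,v)\ge{}&G(x,v)G(u,y)-2G(x,y)E_S(u,v)\\
&-4\sum_{z\in S}(GA)(x,z)\,G(z,y)\,(GA)(u,z)\,G(z,v).
\end{split}
\end{equation}
\end{proposition}

We view a permanent as a sum over matchings of a bipartite graph. Each site $x$ gives a \textit{row} and a \textit{column}, and the edge $(x,y)$ from row $x$ to column $y$ has weight $A(x,y)$. A matching has \textit{holes} $(U;U')$ if it covers all vertices except the rows in $U$ and the columns in $U'$. The union of two matchings consists of alternating paths, alternating cycles and doubled edges. To \textit{switch} two matchings along a path is to exchange their edges on that path.

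\subsection{Auxiliary lemmas}

\begin{lemma}\label{l:basic}
We have $(GA)(x,x)=1$ and $G\le I+GJ$. In particular $GA\le I+2GJ$.
\end{lemma}

\begin{proof}
The identity is the expansion of $Z$ along row $x$, and it implies $G(x,x)\le1$. If $x\ne y$, a matching with holes $(x;y)$ contains an edge $(y,p)$ with $p\ne y$. Replace it by $(y,y)$, which has weight at least one. This gives $Z(x;y)\le\sum_pZ(x;p)J(y,p)$.
\end{proof}

\begin{lemma}[Comparison of two models]\label{l:simon}
Let $A_1,A_2$ be matrices as above on sets $\Lambda_1,\Lambda_2$ that both contain $S$. Suppose that $A_1\le\lambda A_2$ and $A_2\le\lambda A_1$ on $S\times S$. Then, for $x\in S$ and $y\in\Lambda_1$,
\begin{align*}
\lambda^{-2|S|}G_1(x,y)\le G_2(x,y)\id_{\{y\in S\}}&+\sum_{p\in S,\ z\in\Lambda_1\setminus S}G_2(x,p)A_1(z,p)G_1(z,y)\\
&+\sum_{z\in S,\ p\in\Lambda_2\setminus S}G_2(x,p)A_2(z,p)G_1(z,y).
\end{align*}
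\end{lemma}

\begin{proof}
Take a matching $M_1$ for $A_1$ with holes $(x;y)$, and a perfect matching $M_2$ for $A_2$. Walk from row $x$, leaving each row along $M_2$ and each column along $M_1$. No vertex is repeated. Stop on leaving $S$ or on reaching column $y$.

If the walk stays in $S$, switch along it. Then $M_1$ becomes perfect and $M_2$ acquires holes $(x;y)$. Otherwise the walk first leaves $S$ by an edge $(z,p)$. Either this edge belongs to $M_1$ and $z\notin S$, or it belongs to $M_2$ and $p\notin S$. Delete it, and switch along the preceding part of the walk. In both cases the new $M_1$ has holes $(z;y)$ and the new $M_2$ has holes $(x;p)$.

The switched path is the component of row $x$ in the union of the new matchings, so each of these maps is injective. At most $2|S|$ edges are switched, and all of them lie in $S\times S$. Summing the weights and dividing by $Z_1Z_2$ gives the claim.
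\end{proof}

When $A_1=A_2=A$, the proof also shows that
\begin{equation}\label{e:exit}
\text{the pairs $(M_1,M_2)$ whose walk leaves $S$ have total weight at most }Z^2E_S(x,y).
\end{equation}

The next lemma is the graphical condensation argument of Kuo \cite{K04}; see also \cite{KRS96}.

\begin{lemma}\label{l:kuo}
Let $W$ be the total weight of the pairs $(M_1,M_2)$, with holes $(x;y)$ and $(u;v)$ respectively, whose union does not connect row $u$ to column $v$. Then
\begin{equation}\label{e:kuo}
\Gamma(x,y;u,v)=G(x,v)G(u,y)-2W/Z^2,\qquad 0\le W/Z^2\le G(x,v)G(u,y).
\end{equation}
Moreover, for fixed $v,v'$ the function $F(u,u'):=G(u,u';v,v')$ satisfies
\begin{equation}\label{e:ptol}
F(u_1,u_3)F(u_2,u_4)\le F(u_1,u_2)F(u_3,u_4)+F(u_2,u_3)F(u_1,u_4).
\end{equation}
\end{lemma}

\begin{proof}
If $x=u$ or $y=v$ then $W=Z(x;y)Z(u;v)=Z(x;v)Z(u;y)$, and \eqref{e:kuo} is immediate. Otherwise consider the multigraphs in which rows $x,u$ and columns $y,v$ have degree one and all other vertices have degree two. Weight each one by the product of its edge weights, times $2$ for each cycle of length at least four. Let $W_1,W_2,W_3$ be the total weights of those whose two paths give the pairings $(xy)(uv)$, $(xv)(uy)$ and $(xu)(yv)$. When such a multigraph is split into two matchings, the ends of a path are covered by the same matching exactly when one is a row and the other a column. Hence
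\begin{gather*}
Z\,Z(x,u;y,v)=W_1+W_2,\\
Z(x;y)Z(u;v)=W_1+W_3,\qquad Z(x;v)Z(u;y)=W_2+W_3,
\end{gather*}
and $W=W_3$. This proves \eqref{e:kuo}.

Inequality \eqref{e:ptol} is trivial if two of the $u_i$ coincide. Otherwise delete columns $v,v'$ and repeat the argument with the four rows $u_i$ as the vertices of degree one. Each of the three products in \eqref{e:ptol} is then the sum of a different two of the three pairing weights, divided by $Z^2$.
\end{proof}

Finally we relate $G$ to the cycles of the permutation with law $P(\pi)\propto\prod_xA(x,\pi(x))$.

\begin{lemma}\label{l:cycles}
For $u\ne v$,
\begin{equation}\label{e:cycup}
P(u\leftrightarrow v)\le G(u,v)\,(JGJ)(u,v)+(GJ)(u,v)\,(JG)(u,v).
\end{equation}
For all $u,u',v,v'$,
\begin{equation}\label{e:cyclow}
P(u\leftrightarrow v)\ge J(u,u')J(v,v')\,G(u,u';v,v').
\end{equation}
\end{lemma}

\begin{proof}
Suppose $u\leftrightarrow v$, and let $u'=\pi(u)$ and $v'=\pi(v)$. Delete these two jumps and reverse the path from $u'$ to $v$. The result has holes $(u,u';v,v')$, and the map is injective given $u',v'$. Since $A$ is symmetric,
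\[ P(u\leftrightarrow v)\le\sum_{u',v'}J(u,u')J(v,v')G(u,u';v,v'). \]
By \eqref{e:kuo}, $G(u,u';v,v')\le G(u,v)G(u',v')+G(u,v')G(u',v)$, which gives \eqref{e:cycup}.

For \eqref{e:cyclow} we may assume that $u\ne u'$ and $v\ne v'$. A matching with holes $(u,u';v,v')$ encodes some cycles and two disjoint directed paths, possibly of length zero, from $\{v,v'\}$ to $\{u,u'\}$. Reverse the path ending at $u'$. Then join the two paths into one cycle by adding the jump $u\to u'$ and a jump between $v$ and $v'$. The reversed path runs from $u'$ to the first visit to $\{v,v'\}$, so this map is injective.
\end{proof}

\subsection{Proof of the tree diagram bound}

\begin{proof}[Proof of Proposition \ref{p:tree}]
The bound \eqref{e:leb} follows from \eqref{e:kuo}. For \eqref{e:tree} we must bound $W$.

Consider triples $(M_1,M_2,M_3)$ in which $M_1$ has holes $(x;y)$, $M_2$ has holes $(u;v)$ and $M_3$ is perfect. Let $\gamma_1$ be the path from row $x$ to column $y$ in $M_1\cup M_3$. Let $\gamma_2$ be the path from row $u$ to column $v$ in $M_2\cup M_3$. We claim that
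\begin{equation}\label{e:meet}
WZ\le\text{the total weight of the triples in which $\gamma_1$ and $\gamma_2$ share a vertex}.
\end{equation}
Indeed, $(M_1,M_2,M_3)\mapsto(M_3\triangle\gamma_1,M_2,M_1\triangle\gamma_1)$ is an involution that preserves both the weight and $\gamma_1$. The new perfect matching agrees with the old $M_1$ at all vertices off $\gamma_1$. So if the new $\gamma_2$ avoids $\gamma_1$, then it connects row $u$ to column $v$ in the old $M_1\cup M_2$. This proves \eqref{e:meet}.

By \eqref{e:exit}, the triples in which $\gamma_2$ leaves $S$ have weight at most $Z^3G(x,y)E_S(u,v)$. In each remaining triple counted in \eqref{e:meet}, consider the first vertex of $\gamma_2$ that lies on $\gamma_1$. Both paths contain the $M_3$-edge at each of their vertices, and both traverse it from row to column. Hence this vertex is a row $z\in S$.

Suppose first that $z\notin\{x,u\}$. Let $p$ and $q$ be the columns preceding $z$ on $\gamma_1$ and $\gamma_2$. The part of $\gamma_1$ from $x$ to $p$ and the part of $\gamma_2$ from $u$ to $q$ are vertex-disjoint. Delete $(z,p)$ from $M_1$ and $(z,q)$ from $M_2$. Switch $M_1,M_3$ along the first part, and $M_2,M_3$ along the second. The three new matchings have holes
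\[ (z;y),\qquad(z;v),\qquad(x,u;p,q). \]
The two switched paths are the component of row $x$ in the new $M_1\cup M_3$ and the component of row $u$ in the new $M_2\cup M_3$. The map is therefore injective given $z,p,q$. After division by $Z^3$, the contribution of $z$ is at most
\[ G(z,y)G(z,v)\sum_{p,q}A(z,p)A(z,q)G(x,u;p,q), \]
which by \eqref{e:leb} is at most
\[ 2\,G(z,y)G(z,v)\,(GA)(x,z)\,(GA)(u,z). \]
If $z=x$ we omit the operation on $\gamma_1$, and if $z=u$ we omit the one on $\gamma_2$. The last bound still holds because $(GA)(z,z)=1$. Summing over $z\in S$ and using \eqref{e:kuo} gives \eqref{e:tree}.
\end{proof}

\section{The subcritical regime: A finite-size criterion}\label{s:sub}

We return to the torus. Write
\[ t=t(\beta):=\sum_xJ_\beta(x),\qquad J'_\beta:=VJ_\beta=-\partial_\beta J_\beta,\qquad g:=G^N_\beta(0,\cdot), \]
and let $B_R:=\{-R,\dots,R\}^d$. We omit the subscript $\beta$ when it is clear. The only assumption needed in this section is that, for some $a\in(0,1]$,
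\begin{equation}\label{e:moment}
\sup_{\beta:\,t(\beta)\le2}\ \sum_x\big(|x|_1^aJ_\beta(x)+J'_\beta(x)\big)<\infty .
\end{equation}
This holds in cases (A)--(D). Unless stated otherwise, the constants $c,C>0$ depend only on $d$, $w$ and $V$.

For $R<N/2$ define the \textit{truncated bubble} and the \textit{exit weight}
\[ b_R:=\|A*g\|_{\ell^2(B_R)}\,\|J'*g\|_{\ell^2(B_R)},\qquad\varepsilon_R:=\sum_{(z,p)\in\partial B_R}g(p)J(z,p)(J'*g)(z). \]

\begin{proposition}[Finite-size criterion]\label{p:crit}
Let $t(\beta)\le2$ and $s\in(0,1]$. There are integers $L\le Cs^{-2/a}$ and $N_0=N_0(\beta,s)$ with the following property. Suppose that, for some $N\ge N_0$ and some $R<N/2$,
\begin{equation}\label{e:crit}
b_R\le2^{-9}\qquad\text{and}\qquad\varepsilon_R\le2^{-7}/|B_L|.
\end{equation}
Then $\chi^{N'}_{\beta+s}\le24/s$ for every $N'\ge N_0$. If $J_\beta$ has an exponential moment, then also $\sup_{N'}\sum_yG^{N'}_{\beta+s}(0,y)e^{\eta|y|_1}<\infty$ for some $\eta>0$, where $|y|_1$ is the distance on the torus.
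\end{proposition}

\subsection{Deforming the model}

Fix $L<N/2$, write $B:=B_L$, and assume \eqref{e:crit}. Let $G_0:=G^N_\beta$. Define a non-negative convolution operator on $\T_N$ by
\[ (K_0f)(z):=4\sum_{u\in z+B_R}\ \sum_{v}\big(f(u)+f(v)\big)\,J'(u,v)\,(G_0A)(u,z)\,G_0(z,v). \]
Its total mass is $8\sum_{u\in B_R}(A*g)(u)(J'*g)(u)\le8b_R\le2^{-6}$. Hence $K:=16K_0+J/8$ has mass at most $1/2$. Our profile is
\[ \varphi:=\min\Big\{1,\ \sum_{j\ge0}K^j\id_B\Big\}. \]
Since $K\varphi\le1/2$ and $K\varphi\le\sum_{j\ge1}K^j\id_B$, we have $K\varphi\le\varphi$. Therefore
\begin{equation}\label{e:profile}
\varphi|_B=1,\qquad\sum_z\varphi(z)\le2|B|,\qquad K_0\varphi\le\varphi/16,\qquad J\varphi\le8\varphi.
\end{equation}
Put $\varphi(u,v):=\max\{\varphi(u),\varphi(v)\}$. For $s\in[0,1]$ define the symmetric matrices
\[ J_s(u,v):=J_{\beta+s\varphi(u,v)}(u,v),\qquad A_s:=I+J_s, \]
and let $G_s$ be the corresponding two-point function. For the rest of this section the subscript $s$ refers to this deformed model.

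\begin{lemma}\label{l:flow}
For $s\in(0,1]$, the function $Y:=G_s\id_B$ satisfies
\[ \sum_{z\in B}Y(z)\le\frac{6|B|}s\qquad\text{and}\qquad\sum_z\varphi(z)Y(z)^2\le\frac{121|B|}{s^2}. \]
\end{lemma}

\begin{proof}
Let $\Delta_s:=-\partial_sA_s$. Since $V\ge1$,
\[ \varphi(u)J_s(u,v)\le\Delta_s(u,v)\le\big(\varphi(u)+\varphi(v)\big)J'(u,v). \]
We have $-\partial_sG_s(x,y)=\sum_{u,v}\Delta_s(u,v)\Gamma_s(x,y;u,v)$, and we bound each term by \eqref{e:tree} with $S=u+B_R$. Below, $\varphi$ also denotes the corresponding diagonal matrix.

Suppose that $G_s\le2G_0$ at a given $s$, and recall that $A_s\le A$. The first term of \eqref{e:tree} contributes at least $(G_sJ_s\varphi G_s)(x,y)$.

For the second term, let $E$ denote the exit weights of the undeformed model. The matrix $J'(u,v)E_{u+B_R}(u,v)$ is translation invariant, and its row and column sums equal $\varepsilon_R$. So the second term contributes, in absolute value, at most
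\[ 2G_s(x,y)\cdot4\cdot2\varepsilon_R\sum_z\varphi(z)\le32|B|\varepsilon_R\,G_s(x,y)\le\tfrac14G_s(x,y). \]

By the definition of $K_0$, the third term contributes, in absolute value, at most
\[ 4\sum_z(G_sA_s)(x,z)\,(K_0\varphi)(z)\,G_s(z,y)\le\tfrac14\big((I+2G_sJ_s)\varphi G_s\big)(x,y), \]
where we used \eqref{e:profile} and Lemma \ref{l:basic}. Altogether,
\begin{equation}\label{e:flow}
G_s\le2G_0\quad\Longrightarrow\quad\partial_sG_s\le\tfrac12G_s-\tfrac12G_sJ_s\varphi G_s.
\end{equation}
In particular $G_s\le e^{s/2}G_0$ for as long as $G_s\le2G_0$. There are finitely many entries, each is continuous in $s$, and an entry that vanishes at $s=0$ vanishes for all $s$. Since $e^{1/2}<2$, both inequalities in \eqref{e:flow} hold on all of $[0,1]$.

Lemma \ref{l:basic} gives $G_sJ_s\ge G_s-I$, and so
\[ \partial_sG_s\le G_s-\tfrac12G_s\varphi G_s. \]
Thus $X_s:=e^{-s}G_s\id_B$ is pointwise non-increasing in $s$. Let $q(s):=\sum_{z\in B}X_s(z)$. By the symmetry of $G_s$ and the Cauchy--Schwarz inequality,
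\[ q'(s)\le-\frac12\sum_z\varphi(z)X_s(z)^2\le-\frac{q(s)^2}{2|B|}. \]
Hence $q(s)\le2|B|/s$, whatever the value of $q(0)$. Integrating the first inequality over $[s/2,s]$ gives
\[ \frac s4\sum_z\varphi(z)X_s(z)^2\le q(s/2)\le\frac{4|B|}s. \]
The lemma follows since $Y\le eX_s$.
\end{proof}

\subsection{Returning to the homogeneous model}

\begin{proof}[Proof of Proposition \ref{p:crit}]
We apply Lemma \ref{l:simon} with $S=B$. The first matrix is $A_{\beta+s}$ on $\T_{N'}$, and the second is the deformed matrix $A_s$ on $\T_N$. On $B\times B$ these are two periodisations of the same weights. Given $L$, we may therefore choose $N_0>2L$ so that $\lambda^{2|B|}\le2$ whenever $N,N'\ge N_0$.

Define $\omega$ on $\T_N$ by
\[ \omega(p):=\sum_{z\in\T_{N'}\setminus B}A_{\beta+s}(z,p)\quad(p\in B),\qquad\omega(p):=\sum_{z\in B}A_s(z,p)\quad(p\notin B). \]
Sum the inequality of Lemma \ref{l:simon} over $y\in\T_{N'}$ and average it over $x\in B$. Writing $\chi:=\chi^{N'}_{\beta+s}$, we obtain from Lemma \ref{l:flow} that
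\begin{equation}\label{e:close}
\chi\le2\Big(\frac6s+\kappa\chi\Big),\qquad\text{where }\kappa:=\frac1{|B|}\sum_pY(p)\omega(p).
\end{equation}
On $B$ we have $\omega\le2$, and off $B$ we have $\omega\le J\varphi$. So $\omega\le8\varphi$ by \eqref{e:profile}. Also, by \eqref{e:moment},
\[ \sum_p\omega(p)\le2|B|\sum_{x\in\Z^d}J(x)\min\{1,|x|_1/L\}\le C|B|L^{-a}. \]
The Cauchy--Schwarz inequality and Lemma \ref{l:flow} now give
\[ \kappa\le\frac1{|B|}\Big(8\sum_p\varphi(p)Y(p)^2\Big)^{1/2}\Big(\sum_p\omega(p)\Big)^{1/2}\le\frac{CL^{-a/2}}s. \]
The constant does not depend on $L,R,N$ or $N'$. We fix $L\le Cs^{-2/a}$ so that $\kappa\le1/4$. Since $\chi$ is finite, \eqref{e:close} gives $\chi\le24/s$.

For the last assertion, let $\chi_\eta:=\sum_yG^{N'}_{\beta+s}(0,y)e^{\eta|y|_1}$, and multiply the inequality of Lemma \ref{l:simon} by $e^{\eta|x-y|_1}$ before summing. The triangle inequality gives
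\[ \chi_\eta\le2e^{2dL\eta}\Big[\frac6s+\Big(\kappa+\frac6s\sum_xJ(x)\big(e^{\eta|x|_1}-1\big)\Big)\chi_\eta\Big]. \]
For small $\eta$, independent of $N'$, the coefficient of $\chi_\eta$ on the right is at most $2/3$.
\end{proof}

\section{The supercritical regime: Infrared bounds and spin fields}\label{s:super}

In this section we work in cases (A)--(D) and prove two statements.

\begin{proposition}\label{p:dich}
There are $c,C>0$ such that the following holds whenever $1\le t(\beta)\le2$ and $s\in(0,1]$. If $\liminf_Nm^N_\beta<cs^C$, then the conclusions of Proposition \ref{p:crit} hold at $\beta+s$.
\end{proposition}

\begin{proposition}\label{p:macro}
If $t(\beta)\ge1$ and $\liminf_Nm^N_\beta>0$, then $\liminf_NC^N_\beta/N^d>0$.
\end{proposition}

Write $n:=N^d$ and $\hat f(k):=\sum_xf(x)e^{ik\cdot x}$. Let $k_*:=(\pi,\dots,\pi)$, and let $\T_N^*$ be the dual torus with the two points $0$ and $k_*$ removed. Define
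\[ D:=J/t,\qquad\Phi:=\frac1{1-|\hat D|}=1+|\hat D|\Phi,\qquad\|F\|_N^2:=\frac1n\sum_{k\in\T_N^*}|F(k)|^2. \]
We need the following properties of the weights, whose verification is deferred to Section \ref{s:final}.

\begin{lemma}\label{l:kernel}
Let $\delta>0$. If $d_0$ and $W_0$ are large enough, then the following hold.
\begin{enumerate}
\item Let $\theta$ be a reflection of $\T_N$ in a pair of hyperplanes that bisect bonds in a coordinate direction, and let $\T_+$ be one of the two halves. Then $J$ is $\theta$-invariant, and $(J(x,\theta y))_{x,y\in\T_+}$ is positive semi-definite.
\item In cases \textup{(A), (C), (D)} we have $\hat A>0$, and $\hat A\ge1/3$ if $t\le2$.
\item If $t\ge1$ then $\limsup_N\|\hat D\Phi\|_N<\delta$. If $1\le t\le2$ then $\limsup_N\|\widehat{J'}\Phi\|_N<\delta$.
\end{enumerate}
\end{lemma}

We fix $d_0\ge9$ and $W_0$ so that this holds with $\delta=10^{-5}$.

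\subsection{The infrared bound}

The next bound is known. The method is that of \cite{FSS76,FILS78}. It was adapted to dimers by Salmhofer and Seiler \cite{SS91}, and to permutations in \cite{T22,KTW26}. We include a proof in our normalisation.

\begin{lemma}\label{l:ir}
For every $k\ne0$ in the dual torus, $\hat g(k)\le1/(t-\hat J(k))$.
\end{lemma}

\begin{proof}
Consider the real commutative algebra generated by $a_x,b_x$, $x\in\T_N$, subject to $a_x^2=b_x^2=0$. Let $\int$ extract the coefficient of $\prod_xa_xb_x$, and write $(u,v):=\sum_xu_xv_x$. Then $Z=\int e^{(a,Ab)}$ and $Z(x;y)=\int a_xb_ye^{(a,Ab)}$. Let $\mathcal L:=tI-J$, and for $f:\T_N\to\mathbb R$ put
\[ Z[f]:=\int\exp\big\{(1+t)(a,b)-(a+f,\mathcal L(b+f))\big\}, \]
so that $Z[0]=Z$.

Let a reflection $\theta$ act on the algebra by $a_x\mapsto b_{\theta x}$ and $b_x\mapsto a_{\theta x}$. If $F,F'$ involve only the generators in $\T_+$, then $\int F\,\theta F'=\ell(F)\ell(F')$, where $\ell$ extracts the coefficient of $\prod_{x\in\T_+}a_xb_x$. With $\tilde f:=f\circ\theta$, the exponent in $Z[f]$ has the form
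\[ U(f)+\theta U(\tilde f)+\sum_{x,y\in\T_+}J(x,\theta y)\big[(a_x+f_x)\,\theta(a_y+\tilde f_y)+(b_x+f_x)\,\theta(b_y+\tilde f_y)\big], \]
where $U$ involves only $\T_+$. Diagonalise $J(x,\theta y)$, which is positive semi-definite, and expand the exponential. This gives $Z[f]=\sum_iu_i(f|_{\T_+})u_i(\tilde f|_{\T_+})$ for some real functions $u_i$. Hence $Z[f]^2\le Z[f^+]Z[f^-]$, where $f^+$ and $f^-$ are the $\theta$-invariant functions that agree with $f$ on the two halves.

Now $Z[f]$ is $e^{-(f,\mathcal Lf)}$ times a polynomial in $\mathcal Lf$, so $|Z[f]|$ attains its maximum. Choose a maximiser with the fewest nearest-neighbour bonds on which it is not constant. If there were such a bond, we could reflect through it. Both $f^+$ and $f^-$ would be maximisers, and one of them would have fewer such bonds. So the maximiser is constant, and $Z[f]\le Z$ for all $f$. Expanding to second order in $f$ gives $(\mathcal Lf,G\mathcal Lf)\le(f,\mathcal Lf)$, which is the claim.
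\end{proof}

\subsection{Spin fields}

A lower bound on $\hat g$ comes from writing $G$ as a covariance.

\begin{lemma}\label{l:spin}
There are a translation invariant complex random field $\psi$ on $\T_N$, with expectation $\langle\cdot\rangle$, and a convolution matrix $\Xi$ with $0\le\hat\Xi=O(1)$, such that
\begin{align}
\langle\bar\psi_u\psi_v\rangle&=G(u,v)+\Xi(u,v),\label{e:two}\\
\langle\bar\psi_u\bar\psi_{u'}\psi_v\psi_{v'}\rangle&=G(u,u';v,v')+O\Big(\sum_{x\in\{u,u'\},\,y\in\{v,v'\}}\big(|\Xi(x,y)|+\id_{\{x=y\}}\big)\Big).\label{e:four}
\end{align}
The implied constants may depend on $\beta$ but not on $N$. Moreover $G\le2$, and $\hat\Xi\le3$ if $t\le2$. In case \textup{(B)} we have in addition that $|\psi_x|=1$, that all moments of $\psi$ are real, and that $\hat g(k)+\hat g(k+k_*)\ge0$.
\end{lemma}

\begin{proof}
In cases (A), (C), (D) the matrix $A$ is positive definite. Let $\zeta$ be the circularly symmetric complex Gaussian field with $\mathbb E[\zeta_x\bar\zeta_y]=A(x,y)$. By Wick's formula $Z=\mathbb E\prod_x|\zeta_x|^2$, which is the representation used in \cite{FM}. Set
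\[ \langle\,\cdot\,\rangle:=Z^{-1}\,\mathbb E\Big[\ \cdot\ \prod_x|\zeta_x|^2\Big],\qquad\psi:=A^{-1}\zeta,\qquad\Xi:=A^{-1}. \]
Then $\mathbb E[\psi_x\bar\zeta_y]=\id_{\{x=y\}}$ and $\mathbb E[\psi_x\bar\psi_y]=\Xi(x,y)$, so Wick's formula gives \eqref{e:two}. It follows that $1+\hat A\hat g\ge0$. Hence the entries of $I+GA$ are bounded by its diagonal entries, which equal $2$, and so $G\le GA\le2$. In \eqref{e:four}, the Wick pairings in which no $\psi$ is paired with a $\bar\psi$ sum to $G(u,u';v,v')$. The others give finitely many terms, each an entry $\Xi(x,y)$ times an entry of $G$ or $\Xi$.

In case (B), the off-diagonal edges of the bipartite graph form two copies of the nearest-neighbour torus. One joins even rows to odd columns, and the other joins odd rows to even columns. For $S\subset\T_N$ let $\mathcal Z(S)$ be the total weight of the dimer covers of $\T_N\setminus S$, with weight $e^{-\beta}$ per dimer. Let $X$ consist of the even sites of $U$ and the odd sites of $U'$, and let $X'$ consist of the odd sites of $U$ and the even sites of $U'$. Summing over the set $S$ of fixed points gives
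\begin{equation}\label{e:dd}
Z(U;U')=\sum_{S:\ S\cap(X\cup X')=\emptyset}\mathcal Z(S\cup X)\,\mathcal Z(S\cup X').
\end{equation}
Let the $\psi_x$ be unit complex numbers whose joint density with respect to Haar measure is
\[ Z^{-1}\Big|\sum_S\mathcal Z(S)\prod_{x\in S\text{ even}}\psi_x\prod_{x\in S\text{ odd}}\bar\psi_x\Big|^2. \]
All moments are real. Expanding the square and using \eqref{e:dd}, we get
\[ \Big\langle\prod_{u\in U}\bar\psi_u\prod_{v\in U'}\psi_v\Big\rangle=Z(U;U')/Z \]
whenever $U\cap U'=\emptyset$; both sides vanish if a site is repeated. Together with $G(0,0)\le1$, this gives $G\le1$, and it gives \eqref{e:two} and \eqref{e:four} with $\Xi:=(1-G(0,0))I$. Finally, \eqref{e:dd} shows that the restriction of $G$ to the even sites is a Gram matrix. This is equivalent to $\hat g(k)+\hat g(k+k_*)\ge0$.
\end{proof}

By \eqref{e:two} we have $\hat g\ge-\hat\Xi$. Combined with Lemma \ref{l:ir}, this gives
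\begin{equation}\label{e:twosided}
|\hat g|\le3\Phi\quad\text{on }\T_N^*,\qquad\text{if }1\le t\le2.
\end{equation}
We also recover the known long-range order away from the critical point (compare \cite{T22,KTW26}).

\begin{lemma}\label{l:lro}
If $t>1/(1-2\delta)$ then $\liminf_Nm^N_\beta>0$.
\end{lemma}

\begin{proof}
On $\T_N^*$ we have $\hat A\hat g\le(1/t+|\hat D|)\Phi$. If $\hat A>0$ this follows from Lemma \ref{l:ir}. In case (B) it holds because $\hat D(k+k_*)=-\hat D(k)$, so that Lemmas \ref{l:ir} and \ref{l:spin} give $|\hat g|\le\Phi/t$. Since $|\hat g|\le\chi^N_\beta$ everywhere,
\[ 1=(GA)(0,0)=\frac1n\sum_k\hat A(k)\hat g(k)\le2(1+t)m^N_\beta+\frac1t+2\|\hat D\Phi\|_N.\qedhere \]
\end{proof}

\subsection{Verifying the criterion}

\begin{proof}[Proof of Proposition \ref{p:dich}]
Let $L$ be as in Proposition \ref{p:crit}, and write $m:=m^N_\beta$. Decompose $g=\tilde g+g_0$, where $g_0$ consists of the Fourier modes $0$ and $k_*$. Then $|g_0|\le2m$. For large $N$, \eqref{e:twosided} and Lemma \ref{l:kernel} give
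\[ \|\tilde g\|_2\le4\qquad\text{and}\qquad\|J'*\tilde g\|_2\le3\delta. \]
Let $R_0<N/4$ be a positive integer and put $\mu:=m|B_{2R_0}|^{1/2}$. For every $R\le2R_0$,
\[ b_R\le(12+6\mu)(3\delta+C\mu). \]
Since $36\delta<2^{-9}$, the first condition in \eqref{e:crit} holds if $\mu\le c$.

Next we average $\varepsilon_R$ over $R\in\{R_0+1,\dots,2R_0\}$. A pair $(z,p)$ lies in $\partial B_R$ for at most $|z-p|_1$ of these values, and then one of $z,p$ lies in $B_{2R_0}$. We also have
\[ g(p)\,(J'*g)(z)\le\tilde g(p)^2+(J'*\tilde g)(z)^2+Cm^2. \]
The average is therefore at most
\[ C(1+\mu^2)\sum_xJ(x)\min\{1,|x|_1/R_0\}\le C(1+\mu^2)R_0^{-a}. \]
Take $R_0:=\lceil C|B_L|^{1/a}\rceil$ with $C$ large. If $\mu\le c$, then some $R$ satisfies both conditions in \eqref{e:crit}. As $R_0\le Cs^{-2d/a^2}$, the hypothesis of the proposition gives $\mu\le c$ for arbitrarily large $N$, provided its constants are suitably chosen.
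\end{proof}

\subsection{From long-range order to macroscopic cycles}

\begin{proof}[Proof of Proposition \ref{p:macro}]
In this proof constants may depend on $\beta$. Let $m_*:=\liminf_Nm^N_\beta\in(0,2]$, and define
\[ \sigma:=\frac1n\sum_x\psi_x,\qquad S_z:=\frac1n\sum_x\psi_x\psi_{x+z}. \]
Since $\hat\Xi$ is bounded, $\sum_y|\Xi(0,y)|=O(n^{1/2})$. Hence \eqref{e:four} gives
\begin{equation}\label{e:SS}
\langle\bar S_zS_{z'}\rangle=\frac1n\sum_uG(u,u+z;0,z')+o(1).
\end{equation}
In particular $\langle|S_0|^2\rangle=o(1)$, and by \eqref{e:cyclow},
\begin{equation}\label{e:SC}
C^N_\beta/n\ge J(z)^2\,\langle|S_z|^2\rangle-o(1).
\end{equation}

Let $f:=\id_{B_r}/|B_r|$ and $\xi:=f*\psi$. The variable
\[ T:=\frac1n\sum_x\xi_x^2=\sigma^2+\frac1n\sum_x(\xi_x-\sigma)^2 \]
is a convex combination of the $S_z$ with $z\in B_{2r}$. By \eqref{e:two}, Lemma \ref{l:ir} and the Cauchy--Schwarz inequality, for large $N$,
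\[ \langle|T-\sigma^2|\rangle\le\frac1n\sum_{k\ne0}|\hat f(k)|^2\big(\hat g(k)+\hat\Xi(k)\big)\le C\|f\|_2. \]
Fix $r$ so that the right side is at most $m_*^2/8$. Since $\langle|\sigma|^2\rangle\ge m^N_\beta$, we get $\langle|T|\rangle\ge m_*/2$ for large $N$. So some non-zero $z\in B_{2r}$, depending on $N$, has $\langle|S_z|^2\rangle\ge m_*^2/4$. In cases (A), (C), (D) all jump weights are positive, and \eqref{e:SC} completes the proof.

In case (B) we must replace $z$ by a unit vector. Here $|\psi_x|=1$, so for large $N$
\[ \langle\bar\sigma^2T\rangle\ge\langle|\sigma|^4\rangle-m_*^2/8\ge m_*^2/2. \]
Choose $z'\in B_{2r}$ with $\rho:=\langle\bar\sigma^2S_{z'}\rangle\ge m_*^2/2$. Then $\langle\bar TS_{z'}\rangle\ge m_*^2/4$. Consequently the function $h(z):=\langle\bar S_zS_{z'}\rangle$ is at least $m_*^2/4$ at some point of $B_{2r}$.

We claim that $h$ is asymptotically subadditive. Let $F(u,u'):=G(u,u';0,z')$, which is bounded by \eqref{e:leb}, and let $\rho(u):=n^{-1}\sum_{u'}F(u,u')$. For $u\notin\{0,z'\}$, \eqref{e:four} gives
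\[ \rho(u)-\rho=\langle(\bar\psi_u-\bar\sigma)\,\bar\sigma\psi_0\psi_{z'}\rangle+o(1). \]
By Lemma \ref{l:ir}, the Gram matrix of the variables $\psi_u-\sigma$ has norm $O(N^2)$. Therefore
\[ \sum_u\big|\langle(\bar\psi_u-\bar\sigma)\,\bar\sigma\psi_0\psi_{z'}\rangle\big|^2=O(N^2)=o(n), \]
and $\rho(u)=\rho+o(1)$ for all but $o(n)$ sites $u$. Now average \eqref{e:ptol} over $u_4$, and then over $u_1$ with $u_2=u_1+z_1$ and $u_3=u_2+z_2$. Dividing by $\rho$ and using \eqref{e:SS}, we obtain
\[ h(z_1+z_2)\le h(z_1)+h(z_2)+o(1), \]
as claimed. Hence $h(e)\ge m_*^2/(8dr)-o(1)$ for some unit vector $e$. Since $|S_{z'}|\le1$, we have $\langle|S_e|^2\rangle\ge h(e)^2$, and \eqref{e:SC} applies with $z=e$.
\end{proof}

\section{Completing the proof of the main results}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:main2}]
The function $t$ is continuous and strictly decreasing to zero, and it exceeds $2$ for small $\beta$. Define $\beta_1$ and $\beta_2$ by $t(\beta_i)=i$. Since $V\ge1$, we have $J_{\beta+s}\le e^{-s}J_\beta$, and so $0<\beta_1-\beta_2\le\log2$. Set
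\[ \beta_c:=\inf\big\{\beta>0:\ \liminf_Nm^N_\beta=0\big\}. \]

First let $\beta>\beta_1$ and $\lambda:=e^{-(\beta-\beta_1)}$. Iterating $G\le I+GJ$ gives
\begin{equation}\label{e:rw}
G^N_\beta\le\sum_{j\ge0}\lambda^jJ_{\beta_1}^j.
\end{equation}
Thus $\chi^N_\beta\le1/(1-\lambda)$, and in cases (A)--(C) the function $g$ has an exponential moment that is bounded in $N$. Together with Lemma \ref{l:lro}, this shows that
\begin{equation}\label{e:window}
1\le t(\beta_c)\le1/(1-2\delta).
\end{equation}
In particular $\beta_2<\beta_c\le\beta_1$.

\smallskip
\textit{Part (3).} For $\beta<\beta_c$, long-range order holds by the definition of $\beta_c$, and Proposition \ref{p:macro} gives macroscopic cycles. If $\beta_2\le\beta<\beta_c$, put $s:=(\beta_c-\beta)/2$. Then $\chi^N_{\beta+s}\to\infty$, so Proposition \ref{p:dich} forces $\liminf_Nm^N_\beta\ge cs^C$.

\smallskip
\textit{Part (2).} If $\beta_c=\beta_1$, the upper bound follows from \eqref{e:rw}. Otherwise there are $\beta'\in[\beta_c,\min\{\beta,\beta_1\})$, arbitrarily close to $\beta_c$, with $\liminf_Nm^N_{\beta'}=0$. Apply Proposition \ref{p:dich} at $\beta'$ with $s=\beta-\beta'$, and let $\beta'\to\beta_c$.

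For the lower bound, \eqref{e:leb} gives $|\partial_\beta\chi^N_\beta|\le\|J'_\beta\|_1(\chi^N_\beta)^2$. Hence, for $\beta_2\le\beta'<\beta_c$,
\[ 1/\chi^N_\beta\le1/\chi^N_{\beta'}+C(\beta-\beta'). \]
Let $N\to\infty$ and then $\beta'\uparrow\beta_c$.

\smallskip
\textit{Part (1).} Every $\beta>\beta_c$ satisfies $\beta\le\beta_c+1$ or $\beta>\beta_1$. So the arguments above bound $\chi^N_\beta$, and in cases (A)--(C) they also bound an exponential moment of $g$. The exponential decay of $P^N_\beta(0\leftrightarrow x)$ then follows from \eqref{e:cycup}. Summing \eqref{e:cycup} gives
\[ C^N_\beta\le1+2\|J*g\|_2^2. \]
If $\beta\le\beta_1$, then $\|J*g\|_2\le6\delta+o(1)$ by \eqref{e:twosided} and the boundedness of $\chi^N_\beta$. If $\beta>\beta_1$, then $\|J*g\|_2\le\delta+o(1)$ by \eqref{e:rw} and Lemma \ref{l:kernel} at $\beta_1$. In both cases $C^N_\beta\le2$ for large $N$.
\end{proof}

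\begin{proof}[Proof of Theorem \ref{t:main1}]
The dichotomy is contained in Theorem \ref{t:main2}. As $d\to\infty$ we may let $\delta\to0$ in \eqref{e:window}. Hence $\coth(\beta_c/2)^d=1+t(\beta_c)\to2$, which gives $2de^{-\beta_c}\to\log2$.
\end{proof}

It remains to check the properties of the weights.

\begin{proof}[Proof of Lemma \ref{l:kernel}]
For $\gamma>0$ put $q:=e^{-\gamma}$ and $b:=2q/(1-q)^2$. Then
\begin{equation}\label{e:ft}
\sum_{x\in\Z^d}q^{|x|_1}e^{ik\cdot x}=(1+\tau)\prod_{i=1}^d\frac1{1+b(1-\cos k_i)},\qquad\tau=\tau(\gamma):=(1+2b)^{d/2}-1.
\end{equation}
Let $D_\gamma(x):=q^{|x|_1}\id_{\{x\ne0\}}/\tau$ and $\epsilon(k):=d^{-1}\sum_i(1-\cos k_i)$. From \eqref{e:ft},
\begin{equation}\label{e:gap}
\frac1{1-\hat D_\gamma(k)}\le1+\frac1{bd\,\epsilon(k)}.
\end{equation}
We also use the mixture formula
\begin{equation}\label{e:mix}
(1+|x|_1/W)^{-d-\alpha}=\frac1{\Gamma(d+\alpha)}\int_0^\infty\lambda^{d+\alpha-1}e^{-\lambda}e^{-\lambda|x|_1/W}\,d\lambda.
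\end{equation}

(1) Invariance is clear. We may take $\T_+=\{1\le x_1\le N/2\}$ and $(\theta y)_1=1-y_1$. In case (B) the matrix is diagonal and non-negative. In the other cases, by \eqref{e:mix}, it suffices to treat the periodisation of $q^{|x|_1}$, which is a product over coordinates. The first factor is
\[ \big(q^{x_1+y_1-1}+q^{N+1-x_1-y_1}\big)/(1-q^N), \]
a sum of two positive semi-definite matrices of rank one. The other factors have positive Fourier transforms. So the tensor product is positive semi-definite.

(2) In case (A), \eqref{e:ft} gives $\hat A\ge1/(1+t)$. In cases (C) and (D), \eqref{e:ft} and \eqref{e:mix} give $\hat A\ge1-e^{-\beta}$. Here $e^{-\beta}=t/\sum_xw(x)$, which is at most $2/3$ if $t\le2$ and $W$ is large.

(3) Let $\|\cdot\|_{L^p}$ refer to normalised Lebesgue measure on $[-\pi,\pi]^d$. For $h\ge0$ and $2\le r<\infty$, Parseval's identity gives
\begin{equation}\label{e:holder}
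\|\hat h\|_{L^r}^r\le\|h\|_1^{r-1}\|h\|_\infty.
\end{equation}
Outside case (B), part (2) gives $\hat D\ge-2/3$ when $t\ge1$, and so $\Phi\le3+1/(1-\hat D)$. We now bound $\Phi$ in $L^p$ for some $p>2$.

In case (A), $t\ge1$ implies $bd\ge\log2$, so $\Phi\le4+2/\epsilon$ by \eqref{e:gap}. In case (B), $\Phi(k)\le1/\epsilon(k)+1/\epsilon(k+k_*)$. Write $\epsilon$ as the mean of its nine-dimensional versions over all sets of nine coordinates. Jensen's inequality then bounds $\|1/\epsilon\|_{L^4}$ by its value for $d=9$, which is finite. In both cases $\|D\|_\infty\le1/(2d)$. If also $t\le2$, then $\|J'\|_\infty\le1/d$ and $\|J'\|_1\le8$. In case (A) this follows from $2dq\le t$ and $\|J'\|_1=2dq(1+t)/(1-q^2)$, with $q=e^{-\beta}$.

In case (C), \eqref{e:gap} gives $\Phi\le C|k|^{-2}$ uniformly in large $W$. In case (D), $D$ is the mixture of the $D_{\lambda/W}$ with respect to the probability measure
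\[ \nu(d\lambda)\propto\tau(\lambda/W)\,\lambda^{d+\alpha-1}e^{-\lambda}\,d\lambda. \]
We have $\tau(\gamma)\le C\gamma^{-d}$ for all $\gamma$, and $\tau(\gamma)\ge c\gamma^{-d}$ for $\gamma\le1$. Hence $\nu([0,u])\ge cu^\alpha$ for $u\le1$. By \eqref{e:gap}, $1-\hat D_{\lambda/W}(k)\ge c$ whenever $\lambda\le\min\{1,|k|\}$. It follows that $\Phi\le C|k|^{-\alpha}$. The constants here depend only on $d$ and $\alpha$. As $d>4$ in (C) and $d>2\alpha$ in (D), there is a $p>2$ such that $\|\Phi\|_{L^p}$ is bounded uniformly in $W$. In both cases $J'=tD$, and $\|D\|_\infty\to0$ as $W\to\infty$.

By H\"older's inequality and \eqref{e:holder}, the norms $\|\hat D\Phi\|_{L^2}$ and $\|\widehat{J'}\Phi\|_{L^2}$ tend to zero as $d\to\infty$ or $W\to\infty$, uniformly over the stated ranges of $t$. Finally, the pointwise bounds on $\Phi$ and dominated convergence show that the Riemann sums $\|\cdot\|_N$ converge to these norms.
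\end{proof}

\begin{thebibliography}{DMPS26}

\bibitem[A82]{A82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. I, II. \textit{Comm. Math. Phys.} 86, 1982.

\bibitem[AB87]{AB87} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \textit{Comm. Math. Phys.} 108, 1987.

\bibitem[ABF87]{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \textit{J. Stat. Phys.} 47, 1987.

\bibitem[B14]{B14} V. Betz. Random permutations of a regular lattice. \textit{J. Stat. Phys.} 155, 2014.

\bibitem[BT]{BT} V. Betz and L. Taggi. Scaling limit of a self-avoiding walk interacting with spatial random permutations. arXiv:1612.07234.

\bibitem[BU09]{BU09} V. Betz and D. Ueltschi. Spatial random permutations and infinite cycles. \textit{Comm. Math. Phys.} 285, 2009.

\bibitem[DH26]{DH26} R. Drogin and F. Hern\'andez. Exponential localization of spatial random permutations in one dimension. arXiv:2603.01242.

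\bibitem[DL26]{DL26} L. D'Alimonte and P. Lammers. Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. arXiv:2603.28734.

\bibitem[DMPS26]{DMPS26} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

\bibitem[DT16]{DT16} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \textit{Comm. Math. Phys.} 343, 2016.

\bibitem[ES]{ES} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.

\bibitem[F82]{F82} J. Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. \textit{Nuclear Phys. B} 200, 1982.

\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \textit{Comm. Math. Phys.} 62, 1978.

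\bibitem[FM]{FM} Y. V. Fyodorov and S. Muirhead. The band structure of a model of spatial random permutation. arXiv:1807.05910.

\bibitem[FSS76]{FSS76} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \textit{Comm. Math. Phys.} 50, 1976.

\bibitem[GLU12]{GLU12} S. Grosskinsky, A. A. Lovisolo and D. Ueltschi. Lattice permutations and Poisson--Dirichlet distribution of cycle lengths. \textit{J. Stat. Phys.} 146, 2012.

\bibitem[GRU07]{GRU07} D. Gandolfo, J. Ruiz and D. Ueltschi. On a model of random cycles. \textit{J. Stat. Phys.} 129, 2007.

\bibitem[H15]{H15} A. Hammond. Sharp phase transition in the random stirring model on trees. \textit{Probab. Theory Related Fields} 161, 2015.

\bibitem[K04]{K04} E. H. Kuo. Applications of graphical condensation for enumerating matchings and tilings. \textit{Theoret. Comput. Sci.} 319, 2004.

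\bibitem[KRS96]{KRS96} C. Kenyon, D. Randall and A. Sinclair. Approximating the number of monomer-dimer coverings of a lattice. \textit{J. Stat. Phys.} 83, 1996.

\bibitem[KTW26]{KTW26} A. Klippel, L. Taggi and W. Wu. Dimer model and random lattice permutations with general weights. arXiv:2609.29671.

\bibitem[L74]{L74} J. L. Lebowitz. GHS and other inequalities. \textit{Comm. Math. Phys.} 35, 1974.

\bibitem[QT23]{QT23} A. Quitmann and L. Taggi. Macroscopic loops in the $3d$ double-dimer model. \textit{Electron. Commun. Probab.} 28, 2023.

\bibitem[S80]{S80} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \textit{Comm. Math. Phys.} 77, 1980.

\bibitem[S93]{S93} A. S\"ut\H{o}. Percolation transition in the Bose gas. \textit{J. Phys. A} 26, 1993.

\bibitem[SS91]{SS91} M. Salmhofer and E. Seiler. Proof of chiral symmetry breaking in strongly coupled lattice gauge theory. \textit{Comm. Math. Phys.} 139, 1991.

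\bibitem[T22]{T22} L. Taggi. Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\Z^d$, $d\ge3$. \textit{Comm. Pure Appl. Math.} 75, 2022.

\bibitem[TW]{TW} L. Taggi and W. Wu. Mermin--Wagner theorem for dimers, monomer double-dimers, and spatial random permutations. arXiv:2312.16911.

\end{thebibliography}

\end{document}
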